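\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\un}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\title{Affine modules as a complete Morita invariant of planar algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the braided category of all Hilbert affine modules determines a subfactor planar algebra of arbitrary depth up to Morita equivalence. Its braided autoequivalences form the Brauer--Picard group, and its Lagrangian algebras, which need not be unital, parametrize the maximal atlas. We also classify the faithful normal braided functors between such categories. The proofs apply to the Drinfeld center of the ind-completion of any rigid $C^*$-tensor category with simple unit.
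\end{abstract}
\maketitle

\section{Introduction}

Let $P$ be the planar algebra of a finite index extremal subfactor $N\subset M$, and let $\cC_P$ be the category of $N$-$N$-bimodules generated by $_NL^2(M)_N$. Das, Ghosh and Gupta defined a fusion and a braiding on the category $\cH(P)$ of Hilbert affine $P$-modules and proved the following.

\begin{thm}[\cite{DGG}]\label{dgg}
The Drinfeld center of $\cC_P$ is contravariantly braided equivalent to the full subcategory $\cF(P)\subset\cH(P)$ of locally finite modules with finite $P$-support.
\end{thm}

Later work removed the finiteness conditions by enlarging the center. By Ghosh--Jones \cite{GJ} and Popa--Shlyakhtenko--Vaes \cite{PSV}, $\cH(P)$ is equivalent, as a $C^*$-category, to the unitary center of the ind-completion of $\cC_P$, which was studied by Neshveyev and Yamashita \cite{NY16}. Jaklitsch and Yamashita \cite{JY} proved a braided version for algebraic representations of tube algebras.

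One motivation given in \cite{DGG} is that, in finite depth, the center controls Morita theory. Two fusion categories are Morita equivalent exactly when their centers are braided equivalent \cite{ENO11}. Morita equivalences correspond to braided equivalences \cite{ENO10}, and indecomposable module categories correspond to Lagrangian algebras \cite{DMNO}. Ostrik--Utiralova \cite{OU} and Shimizu--Yadav \cite{SY} have recently established these theorems for non-semisimple finite tensor categories. All of this assumes finitely many simple objects. In infinite depth it is known that Morita equivalent categories have equivalent centers \cite{Sch,NY16,NY18}, but we know of no converse. For the category $\cF(P)$ of Theorem \ref{dgg} the converse is false (Remark \ref{sharp}).

We show that the whole theory holds for $\cH(P)$. Our main results, collected in Theorem \ref{main}, are the following. No assumption is made on depth or amenability.
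\begin{enumerate}
\item $\cC_P$ and $\cC_{P'}$ are Morita equivalent if and only if $\cH(P)$ and $\cH(P')$ are braided equivalent. It suffices to have a $\mathbb C$-linear braided equivalence, with no condition on adjoints or norms.
\item Every unitary braided equivalence comes from a Morita equivalence, unique up to isomorphism. In particular the group of unitary braided autoequivalences of $\cH(P)$ is the Brauer--Picard group of $\cC_P$.
\item Lagrangian algebras in $\cH(P)$ correspond bijectively to Morita classes of connected Q-systems in $\cC_P$, that is, to the points of the maximal atlas.
\item Every faithful normal unitary braided functor $\cH(P')\to\cH(P)$ is full, and comes from a Morita equivalence between $\cC_{P'}\boxtimes\cE$ and $\cC_P$ for some $\cE$.
\end{enumerate}
The last statement is an infinite depth counterpart of M\"uger's factorization theorem \cite{Mug2}. Faithfulness, which is automatic in finite depth, cannot be omitted from it (Remark \ref{atomic}).

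As in \cite{ENO11}, we transport the canonical commutative algebra of one center to the other, forget its half-braiding, and cut it down to a Q-system. Two things have to be replaced. The canonical algebra now has infinite length and no unit, so the Q-system has to be produced by spectral theory (Lemma \ref{key}). Also, Frobenius--Perron dimensions of the categories are no longer available for recognizing equivalences. We use instead the vanishing of a matrix coefficient of the regular half-braiding of \cite{NY16}.

\section{Preliminaries}

\subsection{Notation}
We follow \cite{NY16}. The letters $\cC,\cD,\cE$ denote essentially small strict rigid $C^*$-tensor categories with simple unit $\un$, direct sums and subobjects. We write $XY$ for the tensor product of objects and $1$ for identity morphisms. Standard solutions of the conjugate equations are $R_X:\un\to\bar XX$ and $\bar R_X:\un\to X\bar X$, and $d_X$ is the dimension. The $W^*$-tensor category $\wh\cC$ consists of orthogonal direct sums of objects of $\cC$. Its dualizable objects are those of $\cC$ \cite[\S3.1]{NY16}.

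An object of $\fZ(\cC)$ is an object $Z\in\wh\cC$ with natural unitaries $c_Y=c^Z_Y:YZ\to ZY$ satisfying $c_{YY'}=(c_Y\ot1)(1\ot c_{Y'})$. The braiding is $\sigma_{Z,Z'}=c^{Z'}_Z$. By \cite[Proposition 3.14]{PSV}, $\fZ(\cC)$ is equivalent to the category of Hilbert space representations of the tube algebra, with $Z$ acting on $\bigoplus_U\Hom(U,Z)$, the sum being over simple $U$.

Functors and isomorphisms are unitary unless we say otherwise, and we suppress the structure maps of tensor functors. A functor is \emph{normal} if it is $\sigma$-weakly continuous on morphism spaces. Equivalences are normal.

\subsection{Morita equivalence}
A \emph{Q-system} is a unital $C^*$-Frobenius algebra $Q\in\cC$ with coisometric multiplication. It is \emph{connected} if $\dim\Hom(\un,Q)=1$. Two Q-systems are Morita equivalent if there is an invertible bimodule between them.

A \emph{linking category} $\cK$ is defined like $\cC$, except that its unit is a finite sum $\bigoplus_i\un_i$ of simple objects and all $\cK_{ij}=\un_i\cK\un_j$ are nonzero. We use standard solutions, so left and right traces agree on each $\cK_{ij}$. The bimodules over finitely many connected Q-systems form a linking category. Conversely, every $\cK$ arises in this way from the Q-systems $Q_i=y_i\bar y_i$ in $\cK_{00}$, with $y_i\in\cK_{0i}$ simple \cite{Mug1}. Hence two linking categories can be glued along a common corner. An object of $\fZ(\cK)$ has the form $Z=\bigoplus_iZ_i$ with $Z_i\in\wh\cK_{ii}$.

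\begin{lem}[\cite{Sch,NY16}]\label{res}
Each functor $\Res_i:\fZ(\cK)\to\fZ(\cK_{ii})$, $Z\mapsto Z_i$, is a braided equivalence.
\end{lem}
\begin{proof}
Take $i=0$ and realize $\cK$ by bimodules as above, with $Q_0=\un$. For $Z\in\fZ(\cK_{00})$, let $Q_i$ act on $ZQ_i$ by multiplication on the right and through $c_{Q_i}$ on the left. For a $Q_i$-$Q_j$-bimodule $Y$, the unitary $c_Y$ maps $Y\ot_{Q_j}ZQ_j=YZ$ onto $ZY=ZQ_i\ot_{Q_i}Y$. So $\bigoplus_iZQ_i$ is an object of $\fZ(\cK)$ restricting to $Z$. Conversely, for $Z\in\fZ(\cK)$ the unitaries $c_{y_i}\ot1:y_iZ_i\bar y_i\to Z_0Q_i$ identify $Z$ naturally with the object built from $Z_0$.
\end{proof}

In particular, if $\cC_Q$ denotes the category of bimodules over a connected Q-system $Q$, then $S_Q(Z)=ZQ$ defines a braided equivalence $\fZ(\cC)\to\fZ(\cC_Q)$.

A \emph{Morita equivalence} from $\cD$ to $\cC$ is a linking category with indices $0,1$, together with tensor equivalences of its corners $\cK_{00},\cK_{11}$ with $\cC,\cD$. It induces the braided equivalence $\Res_0\Res_1^{-1}:\fZ(\cD)\to\fZ(\cC)$. Morita equivalences are composed by gluing, and the induced equivalences compose accordingly.

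Gluing two Morita equivalences from $\cD$ to $\cC$ along $\cD$ gives a linking category $\cK$ with indices $0,0',1$. The identifications with $\cC$ give a tensor equivalence $\Theta:\cK_{00}\to\cK_{0'0'}$. An \emph{isomorphism} between the two Morita equivalences is an invertible object $g\in\cK_{0'0}$ with a monoidal isomorphism $\alpha_X:\Theta(X)\to gX\bar g$, the pair being taken up to isomorphism of $g$. This is the data that makes $g\ot-:\cK_{01}\to\cK_{0'1}$ an equivalence of $\cC$-$\cD$-bimodule categories. The isomorphism classes of Morita equivalences from $\cC$ to itself form the \emph{Brauer--Picard group} $\mathrm{BrPic}(\cC)$.

\subsection{Algebras without unit}
A \emph{condensation algebra} in $\fZ(\cC)$ is a nonzero object $A$ with a morphism $m:AA\to A$ such that
\[
mm^*=1,\qquad m(m\ot1)=m(1\ot m),\qquad m^*m=(1\ot m)(m^*\ot1).
\]
The terminology is that of \cite{CHJP}; see \cite{AH} for the case of Hilbert spaces. Taking adjoints gives $m^*m=(m\ot1)(1\ot m^*)$. We call $A$ \emph{commutative} if $m\sigma_{A,A}=m$. In that case naturality of $c^A$ gives
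\begin{equation}\label{central}
m(\zeta\ot1)=m(1\ot\zeta)\qquad\text{for every }\zeta:\un\to A\text{ in }\wh\cC .
\end{equation}
A \emph{group-like vector} is a nonzero morphism $\xi:\un\to A$ of $\wh\cC$ with $m^*\xi=\xi\ot\xi$. It need not be a morphism of the center.

\begin{lem}\label{gl}
Let $\xi$ be a group-like vector of a commutative condensation algebra $A$. Then $\xi$ is an isometry and $m(\xi\ot1)=m(1\ot\xi)=\xi\xi^*$. The natural endomorphism
\[
\rho_U=(\xi^*\ot1)c^A_U(1\ot\xi)\in\End(U)
\]
is $0$ or $1$ on each simple $U$. Moreover, $\rho_U=1$ if and only if $c^A_U(1\ot\xi)=\xi\ot1$.
\end{lem}
\begin{proof}
Since $m^*$ is an isometry, $\|\xi\|=\|\xi\|^2$. Put $e=m(\xi\ot1)=m(1\ot\xi)$. The Frobenius relations give $\xi\ot e=m^*e=e\ot\xi$, so $e=\xi\xi^*e$. Also $\xi^*m=\xi^*\ot\xi^*$, so $\xi^*e=\xi^*$ and $e=\xi\xi^*$. Next,
$(m^*\ot1)c_U=(1\ot c_U)(c_U\ot1)(1\ot m^*)$.
Composing with $\xi^*\ot\xi^*\ot1$ on the left and $1\ot\xi$ on the right gives $\rho_U=\rho_U^2$. The last assertion holds because $c_U(1\ot\xi)$ and $\xi\ot1$ are isometries.
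\end{proof}

\section{Structure of the regular objects}

This section collects the identities satisfied by the regular half-braidings of \cite{NY16,NY18}. Fix a linking category $\cK$ and an index $0$; the case $\cK=\cC$ is included. The letters $s,t$ run over representatives of the simple objects of the categories $\cK_{i0}$, with $\un_0$ among them. For $X\in\wh\cK_{00}$ put
\[
I(X)=\bigoplus_s sX\bar s,\qquad I(f)=\bigoplus_s1_s\ot f\ot1_{\bar s}.
\]
Let $\iota_X:X\to I(X)$ be the inclusion of the summand $s=\un_0$. We abbreviate $\un_0$ to $\un$ and $\iota_\un$ to $\iota$.

For $Y\in\cK$ and $u\in\Hom(t,Ys)$ define
\[
u^\natural=(d_s/d_t)^{1/2}(1_{\bar tY}\ot\bar R_s^*)(1_{\bar t}\ot u\ot1_{\bar s})(R_t\ot1_{\bar s})\in\Hom(\bar s,\bar tY).
\]
By Frobenius reciprocity, $u\mapsto u^\natural$ is unitary for the inner products $u^*u'$. Set
\[
c_Y=\sum_{s,t,u}u^*\ot1_X\ot u^\natural:\ YI(X)\to I(X)Y,
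\]
where $u$ runs over an orthonormal basis of $\Hom(t,Ys)$. This is unitary, because the $u$ decompose $Ys$ and the $u^\natural$ decompose $\bar tY$. It is independent of the bases and natural in $Y$. It is multiplicative, because $((1\ot u')u)^\natural=(u^\natural\ot1)u'^\natural$. Thus $I$ is a normal functor into $\fZ(\cK)$. Two special cases of the formula are
\begin{equation}\label{special}
c_s(1_s\ot\iota_X)=d_s^{-1/2}\,1_{sX}\ot R_s,\qquad
(\iota_X^*\ot1_{\bar s})c_{\bar s}=d_s^{-1/2}\,R_s^*\ot1_{X\bar s},
\end{equation}
where only the summand $sX\bar s$ of $I(X)$ is involved on the right. In particular,
\begin{equation}\label{vanish}
(\iota^*\ot1)c^{I(\un)}_U(1\ot\iota)=0\qquad\text{for simple }U\in\cK_{00},\ U\not\cong\un.
\end{equation}

\begin{lem}\label{det}
A morphism $f:I(X)\to Z$ of $\fZ(\cK)$ is determined by $f\iota_X$. A morphism $f:Z\to I(X)$ of $\fZ(\cK)$ is determined by $\iota_X^*f$.
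\end{lem}
\begin{proof}
If $f\iota_X=0$, then $(f\ot1)c_s(1\ot\iota_X)=c_s(1\ot f\iota_X)=0$. By \eqref{special} and Frobenius reciprocity, $f$ vanishes on $sX\bar s$. The second statement follows by taking adjoints.
\end{proof}

For $Z\in\fZ(\cK)$ define a unitary
\[
j_{Z,X}=\bigoplus_s(c_s^Z)^*\ot1_{X\bar s}:\ Z\,I(X)\to I(ZX).
\]
Here, and in subscripts below, $Z$ stands for $Z_0$ when an object of $\wh\cK_{00}$ is required. For $u:t\to Ys$, naturality and multiplicativity of $c^Z$ give $c_t^*(1_Z\ot u^*)(c_Y\ot1_s)=(u^*\ot1_Z)(1_Y\ot c_s^*)$. Hence $j_{Z,X}$ is a morphism of $\fZ(\cK)$. It is natural in both variables and satisfies $j_{Z,X}(1\ot\iota_X)=\iota_{ZX}$. Now define coisometries in $\fZ(\cK)$ by
\[
\mu_{X,Y}=I(\iota_X^*\ot1_Y)\,j_{I(X),Y}:\ I(X)I(Y)\to I(XY).
\]
By \eqref{special}, $\mu_{X,Y}$ vanishes on $sX\bar s\,tY\bar t$ for $s\ne t$ and equals $d_s^{-1/2}1_{sX}\ot R_s^*\ot1_{Y\bar s}$ for $s=t$. In particular
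\begin{equation}\label{muiota}
\iota_{XY}^*\mu_{X,Y}=\iota_X^*\ot\iota_Y^*,\qquad \mu_{\un,X}(\iota\ot1)=\iota_X\iota_X^*.
\end{equation}

\begin{lem}\label{ident}
The maps $\mu$ are natural and associative, and
\begin{align}
\mu_{X,YW}^*\,\mu_{XY,W}&=(1\ot\mu_{Y,W})(\mu_{X,Y}^*\ot1),\label{frob}\\
\mu_{X,\un}\,\sigma_{I(\un),I(X)}&=\mu_{\un,X},\label{comm}\\
j_{ZZ',X}&=j_{Z,Z'X}(1\ot j_{Z',X}),\label{jj}\\
\mu_{Z,X}(j_{Z,\un}\ot1)&=j_{Z,X}(1\ot\mu_{\un,X}),\label{jmu}\\
I(c^Z_X)\,\mu_{X,Z}(1\ot j_{Z,\un})&=j_{Z,X}(1\ot\mu_{X,\un})(\sigma_{I(X),Z}\ot1).\label{jc}
\end{align}
Thus $I(\un)$ is a commutative condensation algebra, and $\iota$ is group-like.
\end{lem}
\begin{proof}
Naturality, associativity and \eqref{frob} are read off from the explicit form of $\mu$. For the other identities we use Lemma \ref{det} and compose on the left with the appropriate $\iota^*$. By \eqref{muiota} and naturality of the half-braidings, the two sides then become, respectively,
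\[
\iota^*\ot\iota_X^*,\qquad 1_{ZZ'}\ot\iota_X^*,\qquad 1_Z\ot\iota^*\ot\iota_X^*,\qquad c^Z_X(\iota_X^*\ot1_Z\ot\iota^*).\qedhere
\]
\end{proof}

\begin{lem}\label{inv}
If $\xi:\un_i\to I(\un)$ is nonzero and $\mu_{\un,\un}^*\xi=\xi\ot\xi$, then $\xi=\bar R_g$ for an invertible $g\in\cK_{i0}$.
\end{lem}
\begin{proof}
Write $\xi=\sum_s\lambda_s\bar R_s$. The components of $\mu^*_{\un,\un}\xi$ with $s\neq t$ vanish, so only one coefficient $\lambda=\lambda_g$ is nonzero. Then $d_g^{-1/2}(1\ot R_g\ot1)\bar R_g=\lambda\bar R_g\ot\bar R_g$. Taking norms gives $|\lambda|=d_g^{-1/2}$, and pairing with $\bar R_g\ot\bar R_g$ gives $\lambda=d_g^{-3/2}$. Hence $d_g=\lambda=1$.
\end{proof}

\section{Braided functors between centers}

We first show that a commutative condensation algebra acquires a group-like vector after a Morita equivalence. Such a vector then allows us to descend a braided functor to the underlying tensor categories.

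\begin{lem}\label{key}
Let $A$ be a commutative condensation algebra in $\fZ(\cC)$. There is a connected Q-system $Q\in\cC$ such that $S_Q(A)$ has a group-like vector.
\end{lem}
\begin{proof}
Since $m\ne0$, there are $U\in\cC$ and $v:U\to A$ with $L=m(v\ot1)\neq0$. By Frobenius reciprocity, $K=(1_{\bar U}\ot L)(R_U\ot1_A):A\to\bar UA$ is nonzero. Put $h=K^*K\in\End_{\wh\cC}(A)$. The Frobenius relation gives $L^*L=(1_U\ot m)(w\ot1)$, where $w=(v^*\ot1)m^*v:U\to UA$. Therefore
\[
h=m(\zeta\ot1),\qquad \zeta=(R_U^*\ot1_A)(1_{\bar U}\ot w)R_U:\un\to A .
\]
By \eqref{central} and associativity, $hm=m(h\ot1)=m(1\ot h)$. As $h$ is self-adjoint, the same relations hold for $f(h)$, for every bounded Borel function $f$.

Let $f(\lambda)=\lambda^{-1}$ for $\lambda\ge\|h\|/2$ and $f(\lambda)=0$ otherwise. Then $p=f(h)h$ is a nonzero projection, and $\eta=f(h)\zeta$ satisfies
\[
p\eta=\eta,\qquad m(\eta\ot1)=m(1\ot\eta)=p,\qquad pm=m(p\ot1)=m(1\ot p).
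\]
So the range $pA$ is a $C^*$-Frobenius algebra in $\wh\cC$ with unit $\eta$ and coisometric multiplication. The morphism $m^*\eta$ makes it self-dual, and hence $pA\in\cC$.

The map $\zeta'\mapsto m(\zeta'\ot1)$ identifies $\Hom(\un,pA)$ with the finite dimensional $C^*$-algebra of right module endomorphisms of $pA$. By \eqref{central} these are bimodule endomorphisms. We may therefore replace $p$ by a minimal projection of this algebra, and then $Q=pA$ is a connected Q-system. The coisometry $\pi:A\to Q$ satisfies $\pi m=m_Q(\pi\ot\pi)$.

Consider $\chi=m_Q(\pi\ot1):AQ\to Q$. It is nonzero and right $Q$-linear. It is also left $Q$-linear, because
\[
m_Q(\pi\ot1)c^A_Q=\pi m\,c^A_A(\pi^*\ot1)=\pi m(\pi^*\ot1)=m_Q(1\ot\pi).
\]
Under the identification $AQ\ot_QAQ=AAQ$, the map $\chi\ot_Q\chi$ becomes $\chi(1\ot\chi)=\chi(m\ot1)$. Thus $\chi^*$ is a group-like vector of $S_Q(A)$.
\end{proof}

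\begin{prop}\label{descend}
Let $\Phi:\fZ(\cD)\to\fZ(\cC)$ be a normal braided tensor functor such that $\Phi I(\un)$ has a group-like vector $\xi$. Then there is a fully faithful tensor functor $\Theta:\cD\to\cC$ with the following property. After replacing $\Phi$ by an isomorphic functor, the tensor functor $\fZ(\cD)\to\wh\cC$ underlying $\Phi$ is $Z\mapsto\Theta(Z)$, and
\begin{equation}\label{over}
c^{\Phi Z}_{\Theta X}=\Theta(c^Z_X)\qquad(X\in\cD,\ Z\in\fZ(\cD)).
\end{equation}
\end{prop}
\begin{proof}
Let $T:\fZ(\cD)\to\wh\cC$ be $\Phi$ followed by the forgetful functor, and put $G=TI:\wh\cD\to\wh\cC$. We keep the symbols $\mu,j$ for their images under $T$. Since $\Phi$ is braided, \eqref{comm} and naturality of the half-braiding of $\Phi I(X)$ show that the two formulas
\[
e_X=\mu_{\un,X}(\xi\ot1)=\mu_{X,\un}(1\ot\xi)
\]
define the same endomorphism of $G(X)$. It is natural in $X$, and $e_\un=\xi\xi^*$ by Lemma \ref{gl}.

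From \eqref{frob} and its adjoint we get $\mu_{\un,X}^*e_X=\xi\ot e_X$ and $\mu_{X,\un}^*e_X=e_X\ot\xi$. The first equation gives $e_X^*e_X=e_X$, so $e_X$ is a projection. The second gives
\[
\mu_{X,Y}^*\mu_{X,Y}(e_X\ot1)=(1\ot\mu_{\un,Y})(\mu_{X,\un}^*e_X\ot1)=e_X\ot e_Y .
\]
By associativity, $\mu_{X,Y}(e_X\ot1)=e_{XY}\mu_{X,Y}=\mu_{X,Y}(1\ot e_Y)$. As $\mu_{X,Y}$ is a coisometry, it restricts to a unitary from the range of $e_X\ot e_Y$ onto the range of $e_{XY}$. Hence $\Theta(X)=e_XG(X)$ defines a normal tensor functor $\wh\cD\to\wh\cC$, with structure maps $\mu$ and $\xi$. It preserves dualizability, so it maps $\cD$ into $\cC$.

For $Z\in\fZ(\cD)$ consider the isometry $\theta_Z=j_{Z,\un}(1\ot\xi):TZ\to G(Z)$, which is natural in $Z$. By \eqref{jmu},
\begin{equation}\label{theta}
e_Zj_{Z,\un}=j_{Z,\un}(1\ot\xi\xi^*),\qquad \mu_{Z,X}(\theta_Z\ot1)=j_{Z,X}(1\ot e_X).
\end{equation}
The first equation says that $\theta_Z$ is a unitary onto $\Theta(Z)$. The second, with \eqref{jj}, gives $\mu_{Z,Z'}(\theta_Z\ot\theta_{Z'})=\theta_{ZZ'}$. So $\theta$ is a monoidal isomorphism. Now apply $T$ to \eqref{jc}, compose with $1\ot1\ot\xi$ on the right, and use \eqref{theta}. We obtain
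\[
G(c_X^Z)\,\mu_{X,Z}(1\ot\theta_Z)=\mu_{Z,X}(\theta_Z\ot1)\,c^{\Phi Z}_{G(X)} .
\]
Restricting to $\Theta(X)$ and transporting the half-braidings along $\theta$ gives \eqref{over}.

It remains to show that $\Theta$ is fully faithful. By rigidity it is enough to show that every $v:\un\to\Theta(X)$ is zero when $X\in\cD$ is simple and not isomorphic to $\un$. Put $A=I(\un)$. By \eqref{over} and naturality of $c^{\Phi A}$, we have $\Theta(c^A_X)(v\ot1)=1\ot v$. Compressing by $\Theta(\iota)$ and using \eqref{vanish}, we find
\[
v=\Theta\big((\iota^*\ot1)c^A_X(1\ot\iota)\big)v=0.\qedhere
\]
\end{proof}

For any $\cE$ there is a fully faithful braided tensor functor $\fZ(\cD)\to\fZ(\cD\boxtimes\cE)$, $Z\mapsto Z\boxtimes\un$, where the half-braiding with $\cE$ is the trivial one.

\begin{prop}\label{split}
In Proposition \ref{descend}, $\Theta$ extends to a tensor equivalence $\cD\boxtimes\cE\to\cC$, for some $\cE$, under which $\Phi$ becomes $Z\mapsto Z\boxtimes\un$.
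\end{prop}
\begin{proof}
Regard $\cD$ as a full subcategory of $\cC$. Then $\Phi$ simply extends the half-braiding of each $Z\in\fZ(\cD)$ to $\cC$, compatibly with morphisms and tensor products. We write $c^Z$ for the extension. Apply Lemma \ref{gl} to $A=I(\un)$ and its group-like vector $\iota$, and let $\cE\subset\cC$ consist of the objects $U$ with $\rho_U=1$, that is,
\begin{equation}\label{E}
c^A_U(1\ot\iota)=\iota\ot1 .
\end{equation}
It is closed under sums, subobjects and tensor products. It is closed under duals because $c_{\bar U}$ is the mate of $c_U^*$. By \eqref{vanish}, $\un$ is the only simple object common to $\cD$ and $\cE$.

Let $U\in\wh\cE$ and $X\in\wh\cD$. Since $\mu_{\un,X}$ is a morphism of $\fZ(\cC)$, equations \eqref{muiota} and \eqref{E} give
\[
c_U^{I(X)}(1\ot\iota_X\iota_X^*)=(\iota_X\iota_X^*\ot1)c_U^{I(X)} .
\]
So $c_U^{I(X)}$ restricts to a unitary $\beta_{U,X}:UX\to XU$, natural in both variables. It is multiplicative in $U$ because $c^{I(X)}$ is a half-braiding. It is multiplicative in $X$ because $\mu_{X,Y}$ is a morphism of $\fZ(\cC)$ taking $\iota_X\ot\iota_Y$ to $\iota_{XY}$. Hence $X\boxtimes U\mapsto XU$, with structure maps $1\ot\beta\ot1$, is a tensor functor $\cD\boxtimes\cE\to\cC$. For simple $X$ and $U$, the space $\Hom(\un,XU)=\Hom(\bar X,U)$ is zero unless both are trivial. So the functor is fully faithful.

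Let $W\in\cC$ be simple. The isometry $c_W^A(1\ot\iota):W\to AW$ has a nonzero component $y:W\to s\bar sW$ for some simple $s\in\cD$. By multiplicativity and \eqref{special},
\[
\rho_{\bar sW}=d_s^{-1/2}(R_s^*\ot1_{\bar sW})(1_{\bar s}\ot y),
\]
which is nonzero by Frobenius reciprocity. Therefore $\bar sW$ contains a simple object $U\in\cE$, and $W\subset sU$. Thus the functor is an equivalence.

Finally, $j_{Z,\un}$ is a morphism of $\fZ(\cC)$ and $j_{Z,\un}(1\ot\iota)=\iota_Z$. With \eqref{E} this gives $c_U^{I(Z)}(1\ot\iota_Z)=(\iota_Z\ot1)c^Z_U$ for $U\in\cE$. So $c_U^Z=\beta_{U,Z}$, which says that $\Phi(Z)=Z\boxtimes\un$.
\end{proof}

\begin{thm}\label{functors}
Let $\Phi:\fZ(\cD)\to\fZ(\cC)$ be a normal braided tensor functor with $\Phi I(\un)\ne0$. Then there are a category $\cE$ and a Morita equivalence from $\cD\boxtimes\cE$ to $\cC$ such that $\Phi$ is isomorphic to the composite
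\[
\fZ(\cD)\xrightarrow{\ -\boxtimes\un\ }\fZ(\cD\boxtimes\cE)\xrightarrow{\ \simeq\ }\fZ(\cC).
\]
In particular $\Phi$ is fully faithful. It is an equivalence if and only if $\cE$ is trivial. The centralizer of its image is braided equivalent to $\fZ(\cE)$.
\end{thm}
\begin{proof}
Apply Lemma \ref{key} to $\Phi I(\un)$, and then Propositions \ref{descend} and \ref{split} to $S_Q\Phi$. This gives the factorization. If $U\in\cE$ is a nontrivial simple object, then the regular object $I(\un\boxtimes U)$ of $\fZ(\cD\boxtimes\cE)$ contains $\un\boxtimes U$. So it is not of the form $Z\boxtimes\un$, and $\Phi$ is not an equivalence.

For the last assertion we use the notation of Proposition \ref{split}. Suppose $Y\in\fZ(\cD\boxtimes\cE)$ has trivial double braiding with every $Z\boxtimes\un$. Then $c^A_Y(1\ot\iota)=(c_A^Y)^*(1\ot\iota)=\iota\ot1$, so the underlying object of $Y$ lies in $\wh\cE$. Moreover $c^Y_Z=(c^Z_Y)^*=\beta_{Y,Z}^*$ for all $Z\in\fZ(\cD)$. Each $X\in\cD$ is a summand of $I(X)$, so $c^Y_X=\beta^*_{Y,X}$. Hence $Y=\un\boxtimes Y'$ with $Y'\in\fZ(\cE)$. Conversely, all such objects lie in the centralizer.
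\end{proof}

Applied to the identity functor, the theorem shows that the braiding of $\fZ(\cC)$ is nondegenerate: only multiples of $\un$ centralize everything. Applied to equivalences, it shows that $\fZ(\cE)$ determines the Morita class of $\cE$. So $\cE$ above is determined by $\Phi$ up to Morita equivalence.

\begin{rem}\label{atomic}
The hypothesis $\Phi I(\un)\neq0$ is thus equivalent to faithfulness, and it is needed. Let $\cD$ be the category of finite dimensional $\mathbb Z$-graded Hilbert spaces. Then $\fZ(\cD)$ consists of $\mathbb Z$-graded unitary representations of $\mathbb Z$. Passing to the closed span of the eigenvectors is a normal braided tensor functor, since a convolution with a non-atomic measure on the circle is non-atomic. This functor annihilates $I(\un)=\ell^2(\mathbb Z)$.
\end{rem}

\section{Morita equivalences and Lagrangian algebras}

We now deduce the classification theorems. We begin with equivalences, then treat Lagrangian algebras, and finally remove the unitarity assumption from the criterion for Morita equivalence.

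\begin{thm}\label{brpic}
Every braided equivalence $\fZ(\cD)\to\fZ(\cC)$ is isomorphic to one induced by a Morita equivalence. Isomorphisms between two Morita equivalences correspond bijectively to monoidal isomorphisms between the induced functors. In particular, $\mathrm{BrPic}(\cC)$ is isomorphic to the group of isomorphism classes of braided autoequivalences of $\fZ(\cC)$.
\end{thm}
\begin{proof}
The first assertion is contained in Theorem \ref{functors}. For the second, glue the two Morita equivalences to get $\cK$ and $\Theta:\cK_{00}\to\cK_{0'0'}$. An isomorphism between the induced functors amounts to a monoidal isomorphism $\eta_Z:\Theta(Z_0)\to Z_{0'}$ of functors $\fZ(\cK)\to\fZ(\cK_{0'0'})$.

An isomorphism $(g,\alpha)$ of Morita equivalences gives such an $\eta$ by
\begin{equation}\label{eta}
\eta_Z=(1\ot\bar R_g^*)(c^Z_g\ot1)\,\alpha_{Z_0}.
\end{equation}
By \eqref{special}, $\eta_{I(X)}\Theta(\iota_X)$ is $\alpha_X$ followed by the inclusion of $gX\bar g$ in $I(X)$. So $\eta$ determines $(g,\alpha)$.

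Conversely, let $\eta$ be given. It intertwines the maps $\mu$ and $j$. By Lemma \ref{inv}, $\eta_{I(\un)}\Theta(\iota)=\bar R_g$ for an invertible $g\in\cK_{0'0}$. Hence $\eta_{I(X)}$ carries the projection $\Theta(\mu_{\un,X}(\iota\ot1))=\Theta(\iota_X\iota_X^*)$ to $\mu_{\un,X}(\bar R_g\ot1)$, which is the projection onto $gX\bar g$. So it restricts to a natural unitary $\alpha_X:\Theta(X)\to gX\bar g$. This is monoidal because $\eta$ intertwines the $\mu_{X,Y}$. Finally, compose $\eta_{I(Z_0)}\Theta(j_{Z,\un})=j_{Z,\un}(\eta_Z\ot\eta_{I(\un)})$ with $1\ot\Theta(\iota)$. The result is $\alpha_{Z_0}=((c^Z_g)^*\ot1)(\eta_Z\ot\bar R_g)$, which is \eqref{eta}.
\end{proof}

Let $A$ be a commutative condensation algebra in $\fZ(\cC)$. A \emph{module} is an object $M\in\fZ(\cC)$ with a coisometry $a:AM\to M$ in $\fZ(\cC)$ such that
\[
a(m\ot1)=a(1\ot a),\qquad a^*a=(1\ot a)(m^*\ot1).
\]
It is \emph{local} if $a\sigma_{M,A}\sigma_{A,M}=a$. If $f:M\to M'$ is a module map, the second relation gives $a'^*fa=(1\ot f)a^*a$, so $a'^*f=(1\ot f)a^*$. Thus adjoints of module maps are module maps, and submodules have complements.

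\begin{defn}
$A$ is \emph{Lagrangian} if its module endomorphisms are scalars and every local module is a direct sum of copies of $A$.
\end{defn}

Suppose $A$ has a group-like vector $\xi$. For a module $M$ put $e_M=a(\xi\ot1)$. The module axioms and Lemma \ref{gl} give $e_M^*e_M=e_M$, so $e_M$ is a projection in $\wh\cC$, and
\begin{equation}\label{eM}
e_Ma=ae'=\xi^*\ot e_M,\qquad a(1\ot e_M)=\xi^*\ot e_M,\qquad\text{where } e'=\xi\xi^*\ot1 .
\end{equation}

\begin{lem}\label{gns}
Let $Z\in\fZ(\cC)$, and let $v:\un\to Z$ be an isometry of $\wh\cC$ with $(v^*\ot1)c_U(1\ot v)=0$ for all simple $U\not\cong\un$. There is an isometry $\varphi:I(\un)\to Z$ in $\fZ(\cC)$ with $\varphi\iota=v$.
\end{lem}
\begin{proof}
By \eqref{vanish}, the vectors $v$ and $\iota$ define the same state on the tube algebra. By Lemma \ref{det}, $\iota$ is cyclic. Now use uniqueness of the GNS representation.
\end{proof}

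\begin{thm}\label{lag}
The assignment $Q\mapsto S_Q^{-1}(I(\un))$, with $I(\un)$ formed in $\fZ(\cC_Q)$, is a bijection from Morita classes of connected Q-systems in $\cC$ onto isomorphism classes of Lagrangian algebras in $\fZ(\cC)$.
\end{thm}
\begin{proof}
\emph{The algebra $A=I(\un)$ is Lagrangian.} We take $\xi=\iota$. A module endomorphism $f$ of $A$ commutes with $e_A=\iota\iota^*$. So $f\iota$ is a multiple of $\iota$, and $f$ is a scalar by Lemma \ref{det}. By Zorn's lemma, it remains to embed $A$ in each nonzero local module $M$.

Via $j_{M,\un}$, Lemma \ref{det} shows that a morphism of $\fZ(\cC)$ with source $MA$ is determined by its composite with $1\ot\iota$. For the nonzero morphism $a\sigma_{A,M}^*$ this composite is $e_M$, so $e_M\neq0$. Choose a simple $U$ and an isometry $v:U\to M$ with $e_Mv=v$. Locality gives
\[
v=a(\iota\ot v)=a\,c^A_M(v\ot\iota)=a(1\ot v)c_U^A(1\ot\iota)=v\rho_U,
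\]
where the last step uses \eqref{eM}. So $U=\un$ by \eqref{vanish}. For simple $W$, put $\tau_W=(v^*\ot1)c^M_W(1\ot v)$. Substitute $v=a(\iota\ot v)$ on the right, move $a$ through the half-braiding, and use $v^*a=\iota^*\ot v^*$. This gives $\tau_W=\tau_W\rho_W$, so $\tau_W=0$ unless $W\cong\un$. Lemma \ref{gns} now gives an isometry $\varphi:A\to M$ with $\varphi\iota=v$. It is a module map, because $\varphi m$ and $a(1\ot\varphi)$ both give $v\iota^*$ when composed with $1\ot\iota$.

\emph{Surjectivity.} Let $A$ be Lagrangian. By Lemma \ref{key} we may assume that it has a group-like vector $\xi$. Let $U$ be simple with $\rho_U=1$, and put
\[
M=I(U),\qquad a=I(\xi^*\ot1_U)\,j_{A,U}.
\]
Then $a$ is a coisometry in $\fZ(\cC)$ and $\iota_U^*a=\xi^*\ot\iota_U^*$. Associativity follows from Lemma \ref{det}. So does locality, since
\[
\iota_U^*a\,\sigma_{M,A}\sigma_{A,M}=(\iota_U^*\ot\xi^*)\sigma_{A,M}=\xi^*\ot\iota_U^*,
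\]
where the first equality uses $\rho_U=1$. By \eqref{jj} and naturality of $j$,
\[
j_{A,U}(1\ot a)(m^*\ot1)=I\big((1\ot\xi^*)m^*\ot1_U\big)j_{A,U}=I(\xi\xi^*\ot1_U)j_{A,U}=j_{A,U}\,a^*a .
\]
Thus $M$ is a local module, hence a direct sum of copies of $A$. As $e_A=\xi\xi^*$, the range of $e_M$ is a multiple of $\un$. But $\iota_U^*e_M=\iota_U^*$, so $U\cong\un$.

Lemma \ref{gns} therefore gives an isometry $\varphi:I(\un)\to A$ with $\varphi\iota=\xi$. Give $I(\un)$ the module structure $a$ just constructed. The three morphisms $\varphi^*m$, $a(1\ot\varphi^*)$ and $\mu_{\un,\un}(\varphi^*\ot\varphi^*)$ all give $\xi^*\ot\xi^*$ when composed with $\iota^*$, so they are equal. Hence $\varphi^*$ is a module map, which forces $\varphi\varphi^*=1$, and it is an isomorphism of algebras.

\emph{Injectivity.} Let $\cK$ be the linking category of bimodules over $Q$, $Q'$ and $\un$, with indices $0,1,2$. By Lemma \ref{res}, the algebras attached to $Q$ and $Q'$ correspond to the algebras $I(\un_0)$ and $I(\un_1)$ of $\fZ(\cK)$, formed with base index $0$ and $1$ respectively. If they are isomorphic, then the image of $\iota_{\un_1}$ in $I(\un_0)$ is group-like. Lemma \ref{inv} gives an invertible object of $\cK_{10}$, so $Q$ and $Q'$ are Morita equivalent. Conversely, an invertible $g\in\cK_{10}$ identifies the two algebras through the bijection $s\mapsto sg$ of simple objects. So the assignment is well defined and injective.
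\end{proof}

The next result rests on two known facts. Okayasu \cite{Oka} proved that an algebra isomorphism of von Neumann algebras is a $*$-isomorphism followed by conjugation by a positive invertible element. Reutter \cite{Reu} proved that if $(\Phi,J)$ is a monoidal equivalence of $W^*$-tensor categories and $\Phi$ preserves adjoints, then the unitary part of $J$ is again a monoidal structure on $\Phi$.

\begin{prop}\label{linear}
If there is a $\mathbb C$-linear braided monoidal equivalence $\Phi:\fZ(\cD)\to\fZ(\cC)$, not assumed unitary, then there is a unitary one.
\end{prop}
\begin{proof}
Call a positive invertible $k\in\End(\Phi X)$ \emph{adapted} if $\Phi(f)^*k=k\Phi(f^*)$ for all $f\in\End(X)$. Adapted elements exist by Okayasu's theorem, and they form one orbit under multiplication by positive invertible central elements. If $v:X\to Y$ is an isometry and $k$ is adapted for $Y$, then its \emph{restriction} $\Phi(v)^*k\Phi(v)$ is adapted for $X$.

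Let $G\in\fZ(\cD)$ be a direct sum of representatives of all cyclic representations of the tube algebra, and fix an adapted $k_G$. In any object having $G$ as a direct summand, $G$ has central support $1$. So compression to $G$ is an isomorphism between the centers of the endomorphism algebras, and exactly one adapted element restricts to $k_G$. Let $k_X$ be the restriction to $X$ of this element for $X\oplus G$.

By uniqueness, the corresponding element $k$ for $X\oplus Y\oplus G$ restricts to both $k_X$ and $k_Y$. Let $v,w$ be the inclusions of $X,Y$. For $f:X\to Y$ we get
\[
\Phi(f)^*k_Y=\Phi(v)^*\Phi(wfv^*)^*k\Phi(w)=\Phi(v)^*k\Phi(vf^*)=k_X\Phi(f^*).
\]
Thus $f\mapsto k_Y^{1/2}\Phi(f)k_X^{-1/2}$ is a $*$-functor isomorphic to $\Phi$, and we may assume that $\Phi$ preserves adjoints. Replace its monoidal structure $J$ by the unitary part. The braidings are unitary, so by uniqueness of the polar decomposition the unitary part intertwines them, just as $J$ does.
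\end{proof}

\section{Hilbert affine modules}

It remains to return to planar algebras. For this we check that the known equivalence between $\cH(P)$ and $\fZ(\cC_P)$ respects the fusion and braiding of \cite{DGG}. Compare \cite{JY} for the algebraic setting.

Let $x={}_NL^2(M)_N$, so that $P_{+(k+l)}=\Hom(x^k,x^l)$. Every object of the affine category $AP$ is an isometric retract of an object $+k$, so we need only consider these colors. By \cite[\S3]{DGG}, the space $AP_{+k,+l}$ is spanned by classes $[f]$ of morphisms $f:yx^k\to x^ly$, with $y$ a power of $x$, modulo sliding morphisms around the annulus. This is the annular category of \cite{GJ} with weight set $\{x^k\}_{k\geq0}$. For $Z\in\fZ(\cC_P)$ put
\[
V(Z)_{+k}=\Hom(Z,x^k),\qquad\langle\xi,\zeta\rangle=\Tr(\zeta\xi^*),\qquad[f]\cdot\zeta=(\mathrm{id}\ot\Tr_y)\big(f(1_y\ot\zeta)c_y^*\big).
\]
By \cite[Proposition 3.5]{GJ} and \cite[Proposition 3.14]{PSV}, in the form given in \cite[\S2.3]{NY18}, $V$ is a contravariant equivalence of $C^*$-categories from $\fZ(\cC_P)$ to $\cH(P)$. On objects with $Z\in\cC_P$ it is the functor of Theorem \ref{dgg}.

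\begin{prop}\label{affine}
$V$ is a contravariant braided tensor equivalence.
\end{prop}
\begin{proof}
We use the definitions of \cite[\S4]{DGG}, written in categorical notation. The inner product with values in commutativity constraints is characterized by $\langle\xi,[f]\cdot\zeta\rangle=\Tr(f\kappa_y(\xi,\zeta))$. For $V(Z)$ it is therefore $\kappa_y(\xi,\zeta)=(1\ot\zeta)c_y^*(\xi^*\ot1)$.

The fusion $V(Z)\boxtimes V(Z')$ is densely spanned by vectors $\xi\boxtimes^a\zeta$, where $\xi\in V(Z)_{+k}$, $\zeta\in V(Z')_{+l}$ and $a\in AP_{+(k+l),+n}$. Affine morphisms act on the label $a$. If $a_1^*a_2=[f]$, the inner product is
\[
\langle\xi_1\boxtimes^{a_1}\zeta_1,\ \xi_2\boxtimes^{a_2}\zeta_2\rangle=\Tr\big(f\,(\kappa_y(\xi_1,\xi_2)\ot1)(1\ot\kappa_y(\zeta_1,\zeta_2))\big).
\]
Since $c_y^{ZZ'}=(1\ot c_y^{Z'})(c^Z_y\ot1)$, the product of the two $\kappa$'s is $\kappa_y(\xi_1\ot\zeta_1,\xi_2\ot\zeta_2)$. Hence
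\[
\Omega:\ \xi\boxtimes^a\zeta\longmapsto a\cdot(\xi\ot\zeta)
\]
is a natural isometric module map into $V(ZZ')$. It is onto, because $Z$ and $Z'$ are direct sums of subobjects of powers of $x$. The associativity constraint of \cite{DGG} rebrackets elementary tensors, and the unit constraints insert an element of $P=V(\un)$ beside a vector. So $\Omega$ respects both.

The braiding sends $\xi\boxtimes^a\zeta$ to $\zeta'\boxtimes^{a'}\xi$. Here $\zeta'=(1\ot\zeta\ot1)((c^{Z'}_{x^k})^*\ot1)(1\ot\bar R_{x^k})$ is obtained by passing $2k$ strings around $\zeta$, and $a'$ is $a$ composed with the contraction $1\ot R_{x^k}^*$. Its image under $\Omega$ is
\[
a\cdot\big((1\ot\zeta)(c^{Z'}_{x^k})^*(1\ot\xi)\big)=a\cdot\big((\xi\ot\zeta)\sigma_{Z,Z'}^*\big).
\]
So the braiding of $\cH(P)$ corresponds to $V(\sigma^{-1})$, as required.
\end{proof}

The dualizable objects of $\fZ(\cC_P)$ are those whose underlying object lies in $\cC_P$ \cite[\S3.1]{NY16}. So $\cF(P)$ is exactly the subcategory of dualizable modules. Passing to opposite categories does not affect statements about functors, and it preserves Lagrangian algebras on taking adjoints. Combining Proposition \ref{affine} with Theorems \ref{functors}, \ref{brpic}, \ref{lag} and Proposition \ref{linear}, we obtain our main theorem.

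\begin{thm}\label{main}
Let $P$ and $P'$ be subfactor planar algebras of arbitrary depth. The equivalence of Theorem \ref{dgg} is the restriction to dualizable objects of a contravariant braided equivalence $\fZ(\cC_P)\to\cH(P)$, and the following hold.
\begin{enumerate}
\item $\cC_P$ and $\cC_{P'}$ are Morita equivalent if and only if $\cH(P)$ and $\cH(P')$ are unitarily braided equivalent, if and only if they are equivalent as $\mathbb C$-linear braided monoidal categories.
\item The groupoid of Morita equivalences from $\cC_{P'}$ to $\cC_P$ is equivalent to the groupoid of unitary braided equivalences $\cH(P')\to\cH(P)$. In particular, $\mathrm{BrPic}(\cC_P)\cong\mathrm{Aut}^{\mathrm{br}}(\cH(P))$.
\item Isomorphism classes of Lagrangian algebras in $\cH(P)$ are in bijection with Morita classes of connected Q-systems in $\cC_P$.
\item Every faithful normal unitary braided tensor functor $\cH(P')\to\cH(P)$ is full. It is induced by a Morita equivalence from $\cC_{P'}\boxtimes\cE$ to $\cC_P$, where $\cE$ is determined up to Morita equivalence.
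\end{enumerate}
\end{thm}

\begin{rem}\label{sharp}
In (1), one cannot replace $\cH(P)$ by $\cF(P)$, nor by the category of all locally finite modules. For irrational $t$, let $P_t$ be a diagonal planar algebra \cite{BDG} whose even part is the category of $\mathbb Z^3$-graded Hilbert spaces with associator $\exp(2\pi i\,t\,g_1h_2k_3)$.

A half-braiding makes the degree $g$ part of an object a projective representation of $\mathbb Z^3$, with commutators $\exp(\pm2\pi i\,t\det(g,h,k))$. Taking determinants shows that for $g\neq0$ there is no such representation of finite positive dimension. So the locally finite modules, and likewise $\cF(P_t)$, form the symmetric category of finite dimensional unitary representations of $\mathbb Z^3$, whatever $t$ is.

On the other hand, a connected Q-system in $\cC_{P_t}$ is supported on a finite subgroup, so it is trivial. Morita equivalence therefore reduces to tensor equivalence. The group $GL_3(\mathbb Z)$ acts on $H^3(\mathbb Z^3,\mathbb T)\cong\mathbb T$ through the determinant. By Theorem \ref{main}, $\cH(P_t)$ and $\cH(P_{t'})$ are braided equivalent exactly when $t'\equiv\pm t\pmod 1$.
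\end{rem}

\begin{thebibliography}{DMNO}
\bibitem[AH]{AH} S. Abramsky and C. Heunen, \emph{H*-algebras and nonunital Frobenius algebras: first steps in infinite-dimensional categorical quantum mechanics}, arXiv:1011.6123.
\bibitem[BDG]{BDG} D. Bisch, P. Das and S. K. Ghosh, \emph{The planar algebra of diagonal subfactors}, in: Quanta of Maths, Clay Math. Proc. 11 (2010).
\bibitem[CHJP]{CHJP} Q. Chen, R. Hern\'andez Palomares, C. Jones and D. Penneys, \emph{Q-system completion for C* 2-categories}, arXiv:2105.12010.
\bibitem[DGG]{DGG} P. Das, S. K. Ghosh and V. P. Gupta, \emph{Drinfeld center of planar algebra}, Internat. J. Math. 25 (2014), arXiv:1203.3958.
\bibitem[DMNO]{DMNO} A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik, \emph{The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. 677 (2013).
\bibitem[ENO10]{ENO10} P. Etingof, D. Nikshych and V. Ostrik, \emph{Fusion categories and homotopy theory}, Quantum Topol. 1 (2010).
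\bibitem[ENO11]{ENO11} P. Etingof, D. Nikshych and V. Ostrik, \emph{Weakly group-theoretical and solvable fusion categories}, Adv. Math. 226 (2011).
\bibitem[GJ]{GJ} S. K. Ghosh and C. Jones, \emph{Annular representation theory for rigid C*-tensor categories}, J. Funct. Anal. 270 (2016), arXiv:1502.06543.
\bibitem[JY]{JY} D. Jaklitsch and M. Yamashita, \emph{The braided monoidal structure of tube algebra representations}, arXiv:2511.08482.
\bibitem[M\"ug1]{Mug1} M. M\"uger, \emph{From subfactors to categories and topology I}, J. Pure Appl. Algebra 180 (2003).
\bibitem[M\"ug2]{Mug2} M. M\"uger, \emph{On the structure of modular categories}, Proc. London Math. Soc. 87 (2003).
\bibitem[NY16]{NY16} S. Neshveyev and M. Yamashita, \emph{Drinfeld center and representation theory for monoidal categories}, Comm. Math. Phys. 345 (2016), arXiv:1501.07390.
\bibitem[NY18]{NY18} S. Neshveyev and M. Yamashita, \emph{A few remarks on the tube algebra of a monoidal category}, Proc. Edinb. Math. Soc. 61 (2018), arXiv:1511.06332.
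\bibitem[Oka]{Oka} T. Okayasu, \emph{A structure theorem of automorphisms of von Neumann algebras}, T\^ohoku Math. J. 20 (1968).
\bibitem[OU]{OU} V. Ostrik and A. Utiralova, \emph{A non-semisimple Witt class}, arXiv:2602.10519.
\bibitem[PSV]{PSV} S. Popa, D. Shlyakhtenko and S. Vaes, \emph{Cohomology and $L^2$-Betti numbers for subfactors and quasi-regular inclusions}, Int. Math. Res. Not. (2018), arXiv:1511.07329.
\bibitem[Reu]{Reu} D. Reutter, \emph{Uniqueness of unitary structure for unitarizable fusion categories}, arXiv:1906.09710.
\bibitem[Sch]{Sch} P. Schauenburg, \emph{The monoidal center construction and bimodules}, J. Pure Appl. Algebra 158 (2001).
\bibitem[SY]{SY} K. Shimizu and H. Yadav, \emph{Lagrangian algebras and Brauer--Picard groupoids of finite tensor categories}, arXiv:2611.40776.
\end{thebibliography}
\end{document}
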